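\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{exam}[thm]{Example}
\newtheorem{remark}[thm]{Remark}

\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\F}{\mathbf F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fS}{\mathfrak S}
\newcommand{\rb}{{\bar\rho}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Mat}{\operatorname{Mat}}
\newcommand{\spec}{\operatorname{Spec}}
\newcommand{\spf}{\operatorname{Spf}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\red}{\mathrm{red}}

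\begin{document}
\title{Moduli stacks of flagged prismatic $F$-crystals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K/\Q_p$ be a finite extension and let $\mu$ be a Hodge type.
We construct a moduli stack of prismatic $F$-crystals equipped with a chain of modifications.
It is proper over the Emerton--Gee stack,
it recovers Kisin's crystalline deformation spaces of type $\mu$ after inverting $p$,
and it is cut out by the expected number of equations.
There is no restriction on $p$, the ramification, the rank or the weights.

As a consequence we obtain a sufficient condition, stated purely in characteristic $p$,
for the existence of a crystalline lift with prescribed regular weights.
We also show that certain crystalline deformation rings with weights of size up to about $p^2/n$, where $n$ is the rank, are complete intersections.
In the opposite direction, mod $p$ prismatic $F$-crystals of rank two need not lift with the same bound on the weights,
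so the stack is not flat in general.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $K/\Q_p$ be any extension of finite degree $d$.
Let $L/\Q_p$ be a finite extension receiving all the embeddings $\tau_1,\dots,\tau_d$ of $K$,
with ring of integers $\cO$, uniformizer $\varpi$ and residue field $\F$.
A Hodge type $\mu$ of rank $n$ assigns to each $\tau_j$ a multiset $\{\mu_{j,1},\dots,\mu_{j,n}\}$ of integers.
The cyclotomic character has weight $-1$, and after a twist we may assume that all weights lie in $[0,h]$ with $h\ge1$. Set
\[
d_\mu:=\#\{(j,k,k'):\mu_{j,k}>\mu_{j,k'}\}.
\]
For $\rb:\Gal_K\to\GL_n(\F)$, let $R^\square_\rb$ be the framed deformation ring
and let $R^\mu_\rb$ be Kisin's crystalline quotient of type $\mu$ \cite{Kis08}.

The ring $R^\mu_\rb$ is defined as a flat closure, which says little about its equations.
It is natural to look for a moduli-theoretic construction (see for instance \cite[\S1]{Min26}),
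but constructions that come with a deformation theory have been available only in small weights.
We define a stack $\cY^\mu$ of \emph{flagged $F$-crystals} (Definition \ref{def:Y}) and prove the following in all weights.
Here $\cX_n$ is the Emerton--Gee stack, and a scheme has \emph{virtual dimension $\nu$} if it is locally cut out by $r$ equations in $r+\nu$ variables, for some $r$.

\begin{thm}[Theorem \ref{thm:alg}, Proposition \ref{prop:proper}, Theorem \ref{thm:generic}, Theorem \ref{thm:equations}]
\label{thm:main}
(1) For each $a\ge1$ we have $\cY^\mu\otimes\cO/p^a\cong[Y/J]$,
where $J$ is a smooth affine group scheme over $\cO/p^a$
and $Y$ is a quasi-projective $\cO/p^a$-scheme of virtual dimension $d_\mu+\dim J$.

(2) The \'etale realization $\cY^\mu\to\cX_n$ is representable by algebraic spaces and proper.

(3) Its base change to $\spf R^\square_\rb$ algebraizes to a projective $R^\square_\rb$-scheme $Y^\mu_\rb$, and
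\[
Y^\mu_\rb[1/p]\xrightarrow{\ \cong\ }\spec R^\mu_\rb[1/p].
\]

(4) The complete local ring of $Y^\mu_\rb$ at any closed point has the form
\[
\cO'[\![t_1,\dots,t_{r+n^2+d_\mu}]\!]/(f_1,\dots,f_r)
\]
with $\cO'/\cO$ finite unramified.
\end{thm}

\begin{remark}
(1) The generic fibre in (3) has dimension $n^2+d_\mu$ when it is nonempty, so the count in (4) is that of a complete intersection.

(2) Liu \cite{Liu07} and Min \cite{Min26} define deformation rings that agree with $R^\mu_\rb$ up to $p$-power torsion, after grouping the Hodge types in $[0,h]$.
Their conditions ask for the \emph{existence} of a torsion crystalline or prismatic model.
To our knowledge they give no control on the number of equations.

(3) We do not obtain a moduli description of the flat ring $R^\mu_\rb$ for every $\mu$ and $\rb$.
Theorem \ref{thm:intro-nonflat} shows that $p$-torsion is forced on any moduli problem of $F$-crystals of type $\mu$ that admits all mod $p$ objects with elementary divisors $\mu$.

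(4) Chains of lattices go back to the splitting models of Pappas--Rapoport \cite{PR05}.
Convolution structures and conditions on a monodromy operator have been used to study crystalline deformation spaces, for weights small relative to $p$, by Bartlett \cite{Bar24} and Bartlett--Le Hung--Levin \cite{BLL}.
That the Sen operator acts by scalars on suitable graded pieces is a feature of the $F$-gauges of Bhatt--Lurie \cite{Bha22};
for applications of integral Sen theory to reductions mod $p$ see \cite{GL,BGK}.
The proofs of (2) and (3) in Theorem \ref{thm:main} follow the pattern of \cite{Kis08}.
\end{remark}

The obstacle in large weights is the monodromy condition that singles out crystalline Breuil--Kisin modules.
Kisin's monodromy operator has denominators, and these can be controlled only when $h$ is small:

\begin{center}
\begin{tabular}{lll}
\toprule
\textbf{Field} & \textbf{Weights} & \textbf{Integral model}\\
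\midrule
unramified & $h\le p-2$ & Fontaine--Laffaille modules \cite{FL82}\\
unramified & $h\le p$ & strongly divisible Breuil--Kisin modules \cite{Bar20}\\
arbitrary & $h=1$ & finite flat group schemes \cite{Kis09}\\
arbitrary & arbitrary & flagged $F$-crystals\\
\bottomrule
\end{tabular}
\end{center}

The prismatic descent datum of \cite{BS23} has no denominators, but it involves infinitely many variables and equations.
We reduce it to a finite problem in three steps.
First, crystals modulo a power of the Hodge--Tate ideal, with vanishing Sen operator, form a smooth algebraic stack.
Second, we break the Frobenius into minuscule modifications and prescribe the Sen operator at each stage.
The condition at one stage makes some of the equations at the next stage redundant, and this produces the number $d_\mu$.
Third, Frobenius pullback increases precision, so a flagged $F$-crystal is equivalent to its truncation.
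This last step is a version of the contraction argument of Pappas--Rapoport \cite[Proposition 2.2]{PR09}.

A count of equations is useful because it produces points in characteristic zero.
Write $Z^\mu_\rb$ for the fibre of $\cY^\mu\to\cX_n$ over $\rb$.
It is a projective $\F$-scheme whose definition involves only characteristic $p$ objects,
and it is nonempty if $\rb$ has a crystalline lift of type $\mu$.

\begin{thm}[Theorem \ref{thm:lift}]
Suppose $\mu$ is regular.
If $Z^\mu_\rb$ has an isolated point, then $\rb$ has a crystalline lift of type $\mu$.
If $Z^\mu_\rb=\spec\F$, then $Y^\mu_\rb=\spec R^\mu_\rb$ and $R^\mu_\rb$ is a complete intersection.
\end{thm}

The next result extends Fontaine--Laffaille deformation theory.
Its congruence condition is empty for $h\le p-2$, and it can be met with $h$ as large as about $p^2/n$.

\begin{thm}[Theorem \ref{thm:FL}]
Suppose $K/\Q_p$ is unramified, $\mu$ is regular, and
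\[
\mu_{j,k}-\mu_{j,k'}\not\equiv l \pmod p\qquad\text{for all $j,k,k'$ and all integers } 1\le l\le h/(p-1).
\]
If $\rb$ comes from a mod $p$ $F$-crystal with elementary divisors $\mu$,
then $R^\mu_\rb$ is a nonzero complete intersection and $Y^\mu_\rb=\spec R^\mu_\rb$.
\end{thm}

Some hypothesis is needed for flatness, already in the simplest case.

\begin{thm}[Theorem \ref{thm:nonflat}]
\label{thm:intro-nonflat}
Let $K=\Q_p$, $n=2$, and let $\rb$ be trivial.
Then $\dim Z^\mu_\rb$ is unbounded as $\mu$ varies.
For infinitely many regular $\mu$, the scheme $Y^\mu_\rb$ is not flat over $\cO$,
and some mod $p$ $F$-crystal with elementary divisors $\mu$ has no lift with weights in $[0,h]$.
\end{thm}

\section{Flagged crystals: examples and definitions}

\subsection{Crystals with coefficients}
Let $W$ be the ring of Witt vectors of the residue field of $K$.
Fix a uniformizer $\pi$ of $K$, with monic minimal polynomial $E\in W[u]$.
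Let $\fS=W[\![u]\!]$ with $\varphi(u)=u^p$,
and let $\fS^{(\bullet)}$ be the \v Cech nerve of $(\fS,E)$ in the absolute prismatic site of $\cO_K$.
Write $u_0,\dots,u_i$ for the images of $u$ in $\fS^{(i)}$, and put $u=u_0$, $v=u_1$.
We use two known facts, for which see \cite[Proposition 3.13]{BS22}, \cite[Example 9.6]{BL22b} and \cite{MW}.
\begin{itemize}
\item[(P1)] The ring $\fS^{(1)}$ is topologically generated over $W[\![u,v]\!]$ by the elements $\delta^i(z)$, $i\ge0$, where $z=(v-u)/E(u)$.
\item[(P2)] The $E(u_l)$ are nonzerodivisors generating the same ideal, and $\fS^{(i)}/E$ is the $p$-completed divided power polynomial ring over $\cO_K$ on the $(u_l-u_0)/E(u_0)$, $1\le l\le i$.
\end{itemize}

Let $A$ be an $\cO$-algebra in which $p$ is nilpotent. Set
\[
\fS^{(i)}_A:=\varprojlim_m\,(\fS^{(i)}/E^m)\otimes_{\Z_p}A,
\]
with its $A$-linear Frobenius. Thus $\fS_A=(W\otimes A)[\![u]\!]$.
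By (P2), $E$ is a nonzerodivisor in $\fS^{(i)}_A$, and $\fS^{(i)}_A/E^m$ is a free $A$-module whose formation commutes with base change.
Since $W\otimes A$ is a product of copies of $A$, a projective $\fS_A$-module of rank $n$ is free Zariski locally on $\spec A$.

A \emph{stratification} on an $\fS_A$-module $M$ is an isomorphism $\varepsilon:p_1^*M\to p_0^*M$ over $\fS^{(1)}_A$ satisfying the cocycle condition over $\fS_A^{(2)}$.
A \emph{crystal} is a projective $\fS_A$-module of rank $n$ with a stratification.
An \emph{$F$-crystal} is a crystal $M$ with an isomorphism $\varphi_M:(\varphi^*M)[1/E]\to M[1/E]$ respecting stratifications.
Replacing $\fS_A$ by $\fS_A[1/E]$ gives the notion of a \emph{Laurent $F$-crystal}.
Objects over a finite flat $\cO$-algebra $B$ are compatible systems of objects over the rings $B/p^a$.

A \emph{lattice} in a projective $\fS_A[1/E]$-module $D$ is a finite projective $\fS_A$-submodule $M$ with $M[1/E]=D$.
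If $D$ is stratified, we call $M$ \emph{stable} when $\varepsilon(p_1^*M)\subset p_0^*M$.
A stable lattice is a crystal, because exchanging $u$ and $v$ turns $\varepsilon$ into its inverse.

If $M$ is stratified and $EM=0$, then $p_0^*M=p_1^*M=\bigoplus_l Mz^{[l]}$.
The coefficient of $z$ in $\varepsilon|_M$ is an $\fS_A$-linear endomorphism $\Theta$ of $M$, the \emph{Sen operator}.
It commutes with maps of stratified modules. Its other properties are in Appendix \ref{app:sen}.

\begin{exam}[Twists]
\label{ex:twist}
Let $e_j\in W\otimes\cO$ be the idempotent belonging to $\tau_j|_W$. In $\fS\otimes\cO$ put
\[
x_j:=e_j(u-\tau_j(\pi))+(1-e_j),\qquad g_j:=x_{j+1}\cdots x_d,\qquad c_j:=e_jE/x_j.
\]
Then $g_0=E$, $g_d=1$, $\fS_A/x_j=A$, and $g_j$ divides $c_j$.
The images of $g_j$ and $c_j$ in $(\fS\otimes\cO)/x_j=\cO$ are nonzero.
In particular the ideal $(x_j,g_j)$ contains a power of $p$.

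We have $x_j(v)=x_j(u)(1+c_jz)$, and $1+c_jz$ is a unit of $\fS_A^{(1)}$ since $z$ is nilpotent modulo $E$.
So if $M$ is a stable lattice, then so is $x_j^lM$ for every $l\in\Z$, and modulo $E$
\begin{equation}
\label{eq:twist}
\Theta(x_j^lm)=x_j^l(\Theta+lc_j)m.
\end{equation}
\end{exam}

\begin{exam}[Frobenius pullbacks]
\label{ex:frob}
For any crystal $M$, the stratification on $\varphi^*M/E$ is the identity, so its Sen operator is zero.
This is well known (cf.\ \cite[\S3.6]{BL22a}); here is a proof.

For $l\ge1$ we have $\varphi^l(z)\varphi^l(E)=v^{p^l}-u^{p^l}\in E\fS^{(1)}$.
The image of $\varphi^l(E)$ in $\cO_K$ is nonzero and $\fS^{(1)}/E$ is $p$-torsion free, so $\varphi^l(z)\in E\fS^{(1)}$.
Some $p$-power multiple of $\varphi(\delta^iz)=\delta^i(\varphi z)$ is a polynomial without constant term in $\varphi(z),\dots,\varphi^{i+1}(z)$.
Hence $\varphi(\delta^iz)\in E\fS^{(1)}$ as well.
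By (P1), the map $\varphi:\fS^{(1)}\to\fS^{(1)}/E$ therefore factors through the diagonal $\fS^{(1)}\to\fS$.
The matrix of a stratification restricts to $1$ on the diagonal, and the claim follows.
\end{exam}

\begin{exam}[The case $K=\Q_p$]
Let $M$ be an $F$-crystal over a field of characteristic $p$, with $N:=\varphi^*M\subset M$.
Put $N_i:=M\cap u^{-i}N$.
Then $N_i/N_{i-1}$ embeds in $u^{-i}N/u^{1-i}N$.
By the two previous examples, $\Theta$ acts on it as $-i$.
\end{exam}

Intersections behave badly in families, so we make the chain part of the data and keep the condition on $\Theta$. Put
\[
n_{j,i}:=\#\{k:\mu_{j,k}\ge i\},\qquad\text{so that}\qquad
d_\mu=\sum_{j=1}^d\sum_{i=0}^{h-1}n_{j,i+1}(n_{j,i}-n_{j,i+1}).
\]

\begin{dfn}[Flag]
\label{def:flag}
Let $N$ be a crystal with $\Theta=0$ on $N/EN$.
A \textbf{flag} of type $\mu$ on $N$ is a chain of stable lattices in $N[1/E]$,
\[
N=N_{1,0}\subset N_{1,1}\subset\dots\subset N_{1,h}=N_{2,0}\subset\dots\subset N_{d,h},
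\]
such that for $1\le j\le d$ and $1\le i\le h$:
\begin{itemize}
\item[(F1)] $\gr_{j,i}:=N_{j,i}/N_{j,i-1}$ is an $A$-module direct summand of $x_j^{-1}N_{j,i-1}/N_{j,i-1}$ of rank $n_{j,i}$;
\item[(F2)] $\Theta$ acts on $N_{j,i}/g_jN_{j,i-1}$ as multiplication by $-ic_j$.
\end{itemize}
The module in (F2) is killed by $x_jg_j$, which divides $E$, so its Sen operator is defined.
\end{dfn}

We set $N_{j,-1}:=x_jN_{j,0}$. Then (F1) and (F2) also hold for $i=0$.
Indeed, (F2) then says that $\Theta=0$ on $N_{j,0}/g_{j-1}N_{j,0}$.
For $j=1$ this is the assumption on $N$.
For $j>1$ it follows from (F2) at $(j-1,h)$, because $g_{j-1}$ divides $c_{j-1}$.

\begin{dfn}[Flagged $F$-crystal]
\label{def:Y}
Let $\cY^\mu(A)$ be the groupoid of triples consisting of
a crystal $N$ with $\Theta=0$ on $N/EN$,
a flag of type $\mu$ on $N$ with last term $M$,
and an isomorphism of crystals $\varphi^*M\cong N$.
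\end{dfn}

The composite $\varphi^*M\cong N\subset M$ makes $M$ an $F$-crystal of height at most $h$, that is, $E^hM\subset\varphi_M(\varphi^*M)\subset M$.

\subsection{The scheme of flags}

\begin{prop}
\label{prop:step}
Suppose a chain satisfying Definition \ref{def:flag} is given up to $N_{j,i}$, where $0\le i<h$.
There is a map of projective $A$-modules of ranks $n$ and $n-n_{j,i}$,
\[
\beta:x_j^{-1}N_{j,i}/N_{j,i}\longrightarrow N_{j,i-1}/x_jN_{j,i},
\]
compatible with base change, such that the possible choices of $N_{j,i+1}$ correspond bijectively to the rank $n_{j,i+1}$ direct summands of the source on which $\beta$ vanishes.
\end{prop}

\begin{proof}
Drop $j$ from the notation.
The target is the kernel of the surjection $N_i/xN_i\to\gr_i$, so it is projective of the stated rank.

Consider the operator $T=\Theta+(i+1)c$ on $Q:=x^{-1}N_i/gN_i$.
By \eqref{eq:twist}, multiplication by $x$ identifies it with $\Theta+ic$ on $N_i/xgN_i$.
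By (F2), the latter has image in
\[
gN_{i-1}/xgN_i\cong N_{i-1}/xN_i .
\]
In particular $T(Q)$ is killed by $x$.
As $T$ is $\fS_A$-linear, it factors through $Q/xQ=x^{-1}N_i/N_i$. This defines $\beta$.

Let $N'/N_i$ be a direct summand of $x^{-1}N_i/N_i$.
Then $x^{-1}N_i/N'$ is finite projective over $\fS_A/x$, so $N'$ is a lattice.
The map $\beta$ vanishes on $N'/N_i$ exactly when $\Theta$ acts on $N'/gN_i\subset Q$ as $-(i+1)c$.
This is necessary for (F2).
It is also sufficient, since it implies that $N'$ is stable, by Lemma \ref{lem:sen}(2).
\end{proof}

\begin{cor}
\label{cor:flags}
The flags of type $\mu$ on $N$ are represented by a projective $A$-scheme of virtual dimension $d_\mu$.
\end{cor}

\begin{proof}
By Proposition \ref{prop:step} the functor is a tower.
Each stage is the zero locus of a section of a vector bundle of rank $n_{j,i+1}(n-n_{j,i})$
on a Grassmann bundle of relative dimension $n_{j,i+1}(n-n_{j,i+1})$.
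The differences add up to $d_\mu$, and virtual dimensions add (Appendix \ref{app:count}).
\end{proof}

\subsection{Saturated flags}
Call a chain with last term $M$ \emph{saturated} if
\[
N_{j,i+1}=M\cap x_j^{-1}N_{j,i}\qquad(1\le j\le d,\ 0\le i<h).
\]
A saturated chain is determined by $N$ and $M$, and it satisfies $N_{j,i}=M\cap x_j^{-i}N_{j,0}$.

\begin{lem}
\label{lem:sat}
Over a finite flat $\cO$-algebra, every flag is saturated.
\end{lem}

\begin{proof}
Fix $j$ and drop it from the notation. By (F2), $\Theta=-lc$ on $\gr_l$ for $0\le l\le h$.

Let $1\le i<h$. The kernel of $x:\gr_{i+1}\to\gr_i$ is isomorphic to the intersection of $xN_{i+1}/xN_i$ and $N_{i-1}/xN_i$ inside $N_i/xN_i$.
On the first submodule $\Theta=-ic$, by \eqref{eq:twist}.
The second is filtered by quotients of $\gr_0,\dots,\gr_{i-1}$, so it is killed by $\prod_{l<i}(\Theta+lc)$.
The kernel is therefore killed by $i!\,c^i$.
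Since $\gr_{i+1}$ is $p$-torsion free, $x:\gr_{i+1}\to\gr_i$ is injective.

Now let $0\le i<h$, and let $m\in M$ with $xm\in N_i$.
The class of $m$ in the $p$-torsion free module $M/N_h$ is killed by $x$ and by $g^h$, so it is zero.
The injectivity just proved, applied repeatedly, gives $m\in N_{i+1}$.
\end{proof}

Suppose that we are in one of the following two situations:
\begin{itemize}
\item[(a)] $B$ is the ring of integers of a finite extension of $L$;
\item[(b)] $K/\Q_p$ is unramified and $B$ is a field extension of $\F$.
\end{itemize}
Then $\fS_B$ is a product of regular local rings, and $(x_1),\dots,(x_d)$ are distinct primes of height one.
An $F$-crystal $M$ over $B$ has \emph{elementary divisors $\mu$} if, for each $j$, the elementary divisors of $\varphi_M$ at $(x_j)$ are the $x_j^{\mu_{j,k}}$.

\begin{lem}
\label{lem:exist}
In situations (a) and (b), an $F$-crystal $M$ underlies a saturated flagged $F$-crystal of type $\mu$ if and only if it has elementary divisors $\mu$.
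\end{lem}

\begin{proof}
Put $N=\varphi^*M$. For a saturated chain, localizing at $(x_j)$ identifies $N_{j,i}/N$ with $(M/N)[x_j^i]$.
So the rank of $\gr_{j,i}$ is the number of elementary divisors divisible by $x_j^i$. This proves ``only if''.

Conversely, suppose that $M$ has elementary divisors $\mu$.
Then $N\subset M$, since this holds at every prime of height one, and $\Theta=0$ on $N/EN$ by Example \ref{ex:frob}.
Define the chain recursively by $N_{j,i+1}=M\cap x_j^{-1}N_{j,i}$.
Assume that it satisfies Definition \ref{def:flag} up to $N_{j,i}$, and use the notation of the proof of Proposition \ref{prop:step}.

The module $\gr_{i+1}$ is the kernel of the $\Theta$-equivariant map of free $B$-modules $x^{-1}N_i/N_i\to x^{-1}M/M$.
So it is a $\Theta$-stable direct summand, and its rank is $n_{j,i+1}$.
It embeds equivariantly in $x^{-i-1}N_0/x^{-i}N_0$, on which $\Theta=-(i+1)c$.
Hence $T$ maps $N_{i+1}/gN_i$ into $N_i/gN_i$.
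The image is thus killed by $g$, and it is also killed by $x$.
In case (a) it is zero because $Q$ is $p$-torsion free.
In case (b) it is zero because $(x,g)$ is the unit ideal.
So $\beta(\gr_{i+1})=0$, and the induction continues.

Finally $N_{d,h}=M$, as these two lattices agree at all primes of height one.
\end{proof}

\section{Frobenius contraction of truncated crystals}

In this section we fix $a\ge1$ and work over $\Lambda=\cO/p^a$.

\begin{dfn}
For $m\ge1$, let $\cB_m(A)$ be the groupoid of stratified projective $\fS_A/E^m$-modules of rank $n$ whose Sen operator modulo $E$ is zero.
Let $U_m(A)$ be the set of such stratifications on $(\fS_A/E^m)^n$,
and let $J_m(A):=\GL_n(\fS_A/E^m)$.
\end{dfn}

The group $J_m$ is smooth and affine over $\Lambda$.
Stratifications satisfy flat descent in $A$, because $\fS^{(i)}_A/E^m=(\fS^{(i)}/E^m)\otimes A$.
Hence $\cB_m=[U_m/J_m]$.

\begin{prop}
\label{prop:smooth}
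The functor $U_m$ is an affine space over $\Lambda$, and $U_{m+1}(A)\to U_m(A)$ is surjective for every $A$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:sen}(1), $U_m(A)$ is the set of $\gamma\in\GL_n(\fS_A^{(1)}/E^m)$ with $\gamma\equiv1$ modulo $E$ and $\gamma_{01}\gamma_{12}=\gamma_{02}$.
So $U_1$ is a point.

Lift $\gamma\in U_m(A)$ arbitrarily to a matrix $\tilde\gamma$ modulo $E^{m+1}$.
Since $\tilde\gamma\equiv1$ modulo $E$, the element $\tilde\gamma_{01}\tilde\gamma_{12}\tilde\gamma_{02}^{-1}-1$ is a $2$-cocycle in the complex
\[
\Mat_n\bigl(E^m\fS^{(\bullet)}_A/E^{m+1}\fS_A^{(\bullet)}\bigr).
\]
Changing $\tilde\gamma$ changes it by an arbitrary coboundary.
By Lemma \ref{lem:coh}, $\gamma$ lifts to $U_{m+1}(A)$,
and the lifts form a torsor under the group of $1$-cocycles, which is $\Mat_n(\cO_K\otimes A)$ functorially in $A$.
If $U_m$ is an affine scheme, then lifting its universal point gives $U_{m+1}\cong U_m\times\mathbf A^{dn^2}$.
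\end{proof}

In particular, an object of $\cB_m(A)$ lifts to a crystal Zariski locally on $\spec A$.

All the lattices that occur in Definition \ref{def:flag} lie between $EN$ and $E^{-h}N$.
So a flag is a chain of submodules of the stratified module
\[
E^{-h}N/EN=E^{-h}\fS_A\otimes (N/E^{h+1}N),
\]
subject to conditions that can be read off from this module.
Flags therefore make sense on objects of $\cB_m$ for $m\ge h+1$.
Let $s:\cH_m\to\cB_m$ classify them. Then
\begin{equation}
\label{eq:cart}
\cH_{m+1}=\cH_m\times_{\cB_m}\cB_{m+1},
\end{equation}
and $s$ is projective of virtual dimension $d_\mu$, by Corollary \ref{cor:flags}.

Let $M$ be the last term of a flag on a crystal $N$.
Then $M/E^{m-h}M$ is a subquotient of $E^{-h}N/E^{m-h}N$, so it depends functorially on the associated object of $\cH_m$.
Now assume that $m\ge 2(h+a)$. From $\varphi(E)=E^p+p\delta(E)$ we get
\[
\varphi(E)^{m-h}\in E^{p(m-h-a+1)}\fS_\Lambda\subset E^{m+1}\fS_\Lambda .
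\]
So $M/E^{m-h}M$ determines $\varphi^*M$ modulo $E^{m+1}$.
By the argument of Example \ref{ex:frob}, we obtain morphisms
\[
t:\cH_m\longrightarrow\cB_{m+1},\qquad (N,N_\bullet)\longmapsto\varphi^*M/E^{m+1},
\]
compatible with truncation. The gain from $m$ to $m+1$ is what we will use.

\begin{dfn}
For $m\ge2(h+a)$, let $\cY_m$ be the stack of pairs $(y,\psi)$, where $y\in\cH_m$ and $\psi:t(y)/E^m\to s(y)$ is an isomorphism in $\cB_m$.
\end{dfn}

\begin{lem}
\label{lem:contract}
The truncation $\cY^\mu\otimes\Lambda\to\cY_m$ is an equivalence.
\end{lem}

\begin{proof}
The rings $\fS_A^{(i)}$ are $E$-adically complete, so $\cY^\mu(A)=\varprojlim_m\cY_m(A)$.
It is enough to show that $\cY_{m+1}\to\cY_m$ is an equivalence.

By \eqref{eq:cart}, an object of $\cY_{m+1}$ consists of $y\in\cH_m$, an object $N'\in\cB_{m+1}$,
an isomorphism $\iota:N'/E^m\to s(y)$, and an isomorphism $\psi':t(y)\to N'$.
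Here $t(y)$ does not depend on $N'$.
So the pair $(N',\psi')$ is uniquely isomorphic to $(t(y),\mathrm{id})$.
What remains is $y$ together with $\iota\circ(\psi'\bmod E^m)$, and this is the image of our object in $\cY_m$.
\end{proof}

\begin{thm}
\label{thm:alg}
For $m\ge2(h+a)$ we have $\cY^\mu\otimes\Lambda\cong[Y/J_m]$,
where $Y$ is a quasi-projective $\Lambda$-scheme of virtual dimension $d_\mu+\dim J_m$.
In particular, $\cY^\mu$ is a $p$-adic formal algebraic stack of finite presentation over $\spf\cO$ with affine diagonal.
\end{thm}

\begin{proof}
Let $Y:=\cY_m\times_{\cB_m}U_m$, which is a $J_m$-torsor over $\cY_m$.
The scheme $H:=\cH_m\times_{\cB_m}U_m$ is projective over $U_m$, and has virtual dimension $\dim U_m+d_\mu$ over $\Lambda$.
Let $H'\to H$ be the $J_m$-torsor of bases of $t(y)/E^m$.
There are two maps $H'\to U_m$, given by the matrices of the stratifications of $s(y)$ and of $t(y)/E^m$, and $Y$ is their equalizer.
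By Proposition \ref{prop:smooth}, $Y$ is cut out of $H'$ by $\dim U_m$ equations.
Now apply Lemma \ref{lem:contract}.
\end{proof}

\section{Comparison with $\cX_n$ and $R^\mu_\rb$}

We use the following known results.
\begin{itemize}
\item[(R1)] For $A$ of finite type over $\cO/p^a$, the groupoid $\cX_n(A)$ is functorially equivalent to that of Laurent $F$-crystals of rank $n$ over $A$ \cite[Theorem 1.1]{Min23}.
For finite $A$ it is the groupoid of representations of $\Gal_K$ on projective $A$-modules of rank $n$.
The stack $\cX_n$ is limit preserving, and $\cX_{n,\red}$ is an algebraic stack of finite type and dimension $dn(n-1)/2$ \cite[Theorem 6.5.1]{EG23}.
\item[(R2)] The lattices of height at most $h$ in an \'etale $\varphi$-module over $\fS_A[1/E]$ form a proper algebraic space of finite presentation over $A$ (\cite[Corollary 2.6]{PR09}, \cite[Theorem 3.1.4]{EG23}).
\item[(R3)] \'Etale realization is an equivalence between $F$-crystals over $\Z_p$, of any rank, and lattices in crystalline representations \cite[Theorem 1.2]{BS23}.
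With coefficients as in situation (a), the elementary divisors are the labelled Hodge--Tate weights \cite[\S1.2]{Kis06}.
\item[(R4)] The ring $R^\mu_\rb$ is reduced and $\cO$-flat, and it is zero or equidimensional of dimension $1+n^2+d_\mu$.
A map from $R^\square_\rb$ to a finite local $L$-algebra $C$ factors through $R^\mu_\rb$ if and only if the representation over $C$ is crystalline and its reduction to the residue field of $C$ has Hodge type $\mu$ \cite[Corollary 2.7.7, Theorem 3.3.8]{Kis08}.
\end{itemize}

By (R1) and Theorem \ref{thm:alg}, the rule $M\mapsto M[1/E]$ defines a morphism $\cY^\mu\to\cX_n$.

\begin{prop}
\label{prop:proper}
This morphism is representable by algebraic spaces and proper.
Its base change to $\spf R^\square_\rb$ is the completion of a projective $R^\square_\rb$-scheme $Y^\mu_\rb$.
\end{prop}

\begin{proof}
Let $D$ be a Laurent $F$-crystal over a finite type $\cO/p^a$-algebra $A$.
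The fibre over $D$ classifies stable lattices $M$ of height at most $h$, together with a flag on $\varphi^*M$ that ends at $M$.
Start from the proper space in (R2).
In a local basis of $M$ over an $A$-algebra $A'$, the matrix of the stratification has entries in $E^{-l}\fS^{(1)}_{A'}$ for some $l$.
Stability says that these entries vanish in the free $A'$-module $E^{-l}\fS^{(1)}_{A'}/\fS^{(1)}_{A'}$, which is a closed condition.
Flags on $\varphi^*M$ form a projective scheme by Corollary \ref{cor:flags}, and $N_{d,h}=M$ is a closed condition.
This proves the first assertion.

Over the Artinian quotients of $R^\square_\rb$, the modules $D$ are free and have compatible bases.
The lattices $N_{j,i}$ then define compatible closed immersions of the fibres into a product of affine Grassmannians.
These give compatible ample line bundles, so Grothendieck's algebraization theorem applies.
\end{proof}

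\begin{thm}
\label{thm:generic}
The structure map induces an isomorphism $Y^\mu_\rb[1/p]\cong\spec R^\mu_\rb[1/p]$.
\end{thm}

\begin{proof}
Both $Y^\mu_\rb[1/p]$ and $\spec R^\square_\rb[1/p]$ are Jacobson, and their closed points have residue fields finite over $L$.
Let $C$ be a finite local $L$-algebra.
By properness, any finite set of $C$-points of $Y^\mu_\rb$ is defined over a finite flat $\cO$-subalgebra $B\subset C$ (see the proof of \cite[Proposition 1.6.4]{Kis08}).

Two $B$-points with the same Galois representation have the same lattice $M$ by (R3), and then the same flag by Lemma \ref{lem:sat}.
So the proper map $Y^\mu_\rb[1/p]\to\spec R^\square_\rb[1/p]$ is injective on $C$-points for every $C$. It is therefore a closed immersion.

The representation attached to a $C$-point is crystalline by (R3).
Over the residue field of $C$ it has Hodge type $\mu$, by Lemmas \ref{lem:sat} and \ref{lem:exist}.
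By (R4), the closed immersion factors through $\spec R^\mu_\rb[1/p]$.

Conversely, consider a crystalline lift of type $\mu$ over a ring of integers $B$.
By (R3) it comes from an $F$-crystal $M$ over $\Z_p$ with an action of $B$.
As a maximal Cohen--Macaulay module over the regular ring $\fS_B$, the module $M$ is projective.
Lemma \ref{lem:exist} equips it with a flag.
So every closed point of $\spec R^\mu_\rb[1/p]$ lies in the image. This scheme is reduced, and the theorem follows.
\end{proof}

\begin{thm}
\label{thm:equations}
Let $y$ be a closed point of $Y^\mu_\rb$, let $S$ be its complete local ring, and let $\cO'/\cO$ be the unramified extension with the same residue field as $S$. Then
\[
S\cong\cO'[\![t_1,\dots,t_{r+n^2+d_\mu}]\!]/(f_1,\dots,f_r)
\]
for some $r$, and $\dim S/\varpi=n^2+\dim_y(\cY^\mu\otimes\F)$.
\end{thm}

\begin{proof}
Fix $a$ and write $\cY^\mu\otimes\cO/p^a=[Y/J_m]$ as in Theorem \ref{thm:alg}.
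Lift $y$ to a point $y'$ of $Y$ with the same residue field, by choosing a basis, and let $S'$ be the ring that represents deformations of $y'$.

The ring $S/p^a$ classifies deformations of the flagged $F$-crystal $y$ with a lift of the basis of its Galois representation.
The ring $S'$ classifies deformations of $y$ with a lift of the basis of $N/E^m$.
Keeping track of both bases gives
\[
(S/p^a)[\![X_1,\dots,X_{\dim J_m}]\!]\cong S'[\![X_1',\dots,X'_{n^2}]\!].
\]
This proves the formula for the dimension.
In the notation of Appendix \ref{app:count}, Theorem \ref{thm:alg} gives $\chi_a(S')\ge d_\mu+\dim J_m$.
Hence $\chi_a(S/p^a)\ge n^2+d_\mu$ for every $a$, and Lemma \ref{lem:count} gives the presentation.
\end{proof}

\section{The special fibre of $\cY^\mu$}

Recall that $Z^\mu_\rb$ is the fibre of $Y^\mu_\rb$ over the closed point of $\spec R^\square_\rb$.
The type $\mu$ is \emph{regular} if the $n$ weights at each embedding are distinct. In that case $d_\mu=dn(n-1)/2$.

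\subsection{Isolated points}

\begin{thm}
\label{thm:lift}
Suppose $\mu$ is regular.

(1) If $y$ is an isolated point of $Z^\mu_\rb$, then $Y^\mu_\rb$ is $\cO$-flat and a complete intersection at $y$, and $\rb$ has a crystalline lift of type $\mu$.

(2) If $Z^\mu_\rb=\spec\F$, then $Y^\mu_\rb=\spec R^\mu_\rb$, and $R^\mu_\rb$ is a nonzero complete intersection.
\end{thm}

\begin{proof}
(1) The morphism $\cY^\mu_\red\to\cX_{n,\red}$ is representable and of finite type.
It is quasi-finite at $y$, hence on a neighbourhood of $y$.
By (R1),
\[
\dim_y(\cY^\mu\otimes\F)\le dn(n-1)/2=d_\mu .
\]
In the notation of Theorem \ref{thm:equations} we get $\dim S/\varpi\le n^2+d_\mu$, so $f_1,\dots,f_r,\varpi$ is a regular sequence.
Thus $S$ is an $\cO$-flat complete intersection.
In particular $Y^\mu_\rb[1/p]$ is nonempty, and so $R^\mu_\rb\ne0$ by Theorem \ref{thm:generic}.

(2) The proper map $Y^\mu_\rb\to\spec R^\square_\rb$ is finite, and it is a closed immersion by Nakayama's lemma.
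Its source is $\cO$-flat by (1), and has the same generic fibre as $\spec R^\mu_\rb$. So the two closed subschemes agree.
\end{proof}

\subsection{Beyond the Fontaine--Laffaille range}
In this subsection $K/\Q_p$ is unramified.
Then $c_j=e_j$, and the steps of a flag with index $j$ change only the $j$-th factor of $\fS_A=\prod_jA[\![u]\!]$.

\begin{lem}
\label{lem:charpoly}
For a flagged $F$-crystal $M$ of type $\mu$, the characteristic polynomial of $\Theta$ on $M/x_jM$ is $\prod_k(X+\mu_{j,k})$.
\end{lem}

\begin{proof}
Drop $j$ from the notation. We have $\Theta$-equivariant exact sequences of projective $A$-modules
\begin{gather*}
0\to xN_i/xN_{i-1}\to N_{i-1}/xN_{i-1}\to N_{i-1}/xN_i\to0,\\
0\to N_{i-1}/xN_i\to N_i/xN_i\to\gr_i\to0 .
\end{gather*}
Here $\Theta=-i$ on $\gr_i$ and $\Theta=1-i$ on $xN_i/xN_{i-1}$.
So passing from $N_{i-1}$ to $N_i$ replaces a factor $(X+i-1)^{n_{j,i}}$ of the characteristic polynomial by $(X+i)^{n_{j,i}}$.
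For $N_0$ the polynomial is $X^n$.
\end{proof}

\begin{thm}
\label{thm:FL}
Suppose that $\mu$ is regular, and that $\mu_{j,k}-\mu_{j,k'}\not\equiv l\pmod p$ for all $j,k,k'$ and all integers $1\le l\le h/(p-1)$.
Let $\rb$ be the \'etale realization of an $F$-crystal $\overline M$ over $\F$ with elementary divisors $\mu$.
Then $Z^\mu_\rb=\spec\F$.
Consequently $Y^\mu_\rb=\spec R^\mu_\rb$, and $R^\mu_\rb$ is a nonzero complete intersection.
\end{thm}

\begin{proof}
By Lemma \ref{lem:exist}, $\overline M$ with its saturated flag is an $\F$-point of $Z^\mu_\rb$.
We show that there is only one $A$-point for each nonzero $\F$-algebra $A$. Note that $E=u$ in $\fS_A$.

Let $M$ and $M'$ be the lattices of two $A$-points.
Work locally on $\spec A$, with Frobenius matrices $C$ and $C'$,
and let $b$ be the matrix that expresses a basis of $M$ in a basis of $M'$.
Suppose that $b$ has a pole, of exact order $l\ge1$.
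From $\varphi(b)=C'^{-1}bC$ we get $pl\le l+h$, that is, $l\le h/(p-1)$.
The inclusion $M\subset u^{-l}M'$ induces a nonzero $\Theta$-equivariant map
\[
M/uM\longrightarrow u^{-l}M'/u^{1-l}M'.
\]
By Lemma \ref{lem:charpoly} and \eqref{eq:twist}, the $j$-th factor of the source is killed by $\prod_k(\Theta+\mu_{j,k})$, and that of the target by $\prod_{k'}(\Theta+\mu_{j,k'}+l)$.
These two polynomials are coprime over $\F_p$, which is a contradiction.
So $M\subset M'$, and $M=M'$ by symmetry.

Every $A$-point therefore has lattice $\overline M_A$.
Suppose its flag agrees with the base change of the saturated flag up to $N_{j,i}$.
Then $\gr_{j,i+1}$ lies in the kernel of
\[
x_j^{-1}N_{j,i}/N_{j,i}\to x_j^{-1}\overline M_A/\overline M_A .
\]
Since $A$ is flat over $\F$, this kernel is the next step of the saturated flag.
Both are direct summands of rank $n_{j,i+1}$, so they are equal.
This proves $Z^\mu_\rb=\spec\F$, and Theorem \ref{thm:lift}(2) gives the rest.
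\end{proof}

\subsection{Crystals that do not lift}
Let $K=\Q_p$ and $n=2$, and let $\rb$ be trivial. For $k\ge1$ put
\[
m_l:=p^{2l}+p^{2l+2}+\dots+p^{2k}\quad(0\le l\le k),\qquad s:=m_0,
\]
and consider the regular Hodge type
\[
\mu:=\{(p-2)s+p^{2k},\ (2p-1)s-p^{2k}\}.
\]
Let $h$ be any integer that bounds these two weights.

\begin{thm}
\label{thm:nonflat}
We have $\dim Z^\mu_\rb\ge k$.
If $k\ge6$, then $Y^\mu_\rb$ is not flat over $\cO$.
Moreover, in that case some $F$-crystal with elementary divisors $\mu$, over a finite extension of $\F$,
has no lift with weights in $[0,h]$ to the ring of integers of any finite extension of $L$.
\end{thm}

\begin{proof}
Let $\kappa/\F$ be finite.
The Laurent $F$-crystal of $\rb$ over $\kappa$ has a basis $b_1,b_2$ fixed by $\varphi$ and $\varepsilon$.
For $t\in\kappa^{k-1}\times\kappa^\times$ put $f=\sum_{l=1}^kt_lu^{m_l}$, and let $M_t$ be the lattice spanned by
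\[
w_1=u^{2s}b_1,\qquad w_2=u^s(b_2+fb_1).
\]
In $\fS^{(1)}_\kappa$ we have $v=u(1+z)$, so
\[
\varepsilon(w_1)=(1+z)^{2s}w_1,\qquad
\varepsilon(w_2)=(1+z)^s\bigl(w_2+u^{-s}(f(v)-f(u))w_1\bigr).
\]
Also $z^p=\varphi(z)$ is divisible by $u$, by Example \ref{ex:frob}.
Since $p^{2l}$ divides $m_l$, the element $v^{m_l}-u^{m_l}$ is divisible by $u^{m_l}z^{p^{2l}}$, hence by $u^{m_l+p^{2l-1}}$. As
\[
s-m_l=\frac{p^{2l}-1}{p^2-1}\le p^{2l-1},
\]
we conclude that $u^s$ divides $f(v)-f(u)$. So $M_t$ is stable.

Next,
\[
\varphi(w_1)=u^{2(p-1)s}w_1,\qquad
\varphi(w_2)=u^{(p-1)s}w_2+u^{(p-2)s}(\varphi(f)-f)w_1 .
\]
The smallest valuation of a matrix entry is $(p-2)s+p^{2k}$, and the determinant has valuation $3(p-1)s$.
So $M_t$ has elementary divisors $\mu$, and it defines a point of $Z^\mu_\rb$ by Lemma \ref{lem:exist}.
The lattice $M_t$ determines $f$ modulo $u^s$, and hence $t$.
Thus $t\mapsto M_t$ is an injective morphism from a $k$-dimensional variety to the affine Grassmannian,
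and it lands in the closed image of $Z^\mu_\rb$. This gives $\dim Z^\mu_\rb\ge k$.

For any Hodge type $\mu'$ of rank two, the closure of $Y^{\mu'}_\rb[1/p]$ in $Y^{\mu'}_\rb$ is proper and birational over $\spec R^{\mu'}_\rb$, by Theorem \ref{thm:generic}.
By (R4) it has dimension at most $6$, so it meets $Z^{\mu'}_\rb$ in dimension at most $5$.
Only finitely many $\mu'$ have weights in $[0,h]$.
If $k\ge6$, we can therefore choose $\kappa$ and $t$ so that $M_t$ does not come from any of these closures.
By Lemma \ref{lem:exist}, a lift of $M_t$ with weights in $[0,h]$ would give an integral point of some $Y^{\mu'}_\rb$ specializing to $M_t$. So there is no such lift.
Taking $\mu'=\mu$ also shows that $Y^\mu_\rb$ is not flat.
\end{proof}

\appendix

\section{Sen operators, after Bhatt--Lurie}
\label{app:sen}

The results of this appendix are known; see \cite[\S3.5]{BL22a}, \cite{AHLB} and \cite{MW}.
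We include proofs because we need arbitrary coefficients.

Put $\alpha=E'(\pi)$. Modulo $E$ we have $v=u$ and $E(v)/E(u)=1+\alpha z$.
So the groupoid $\spec(\fS_A^{(\bullet)}/E)$ is the nerve of a flat commutative group scheme $G$ over $\cO_K\otimes A$, with
\[
\cO(G)=\bigoplus_{l\ge0}(\cO_K\otimes A)z^{[l]},\qquad z*z'=z+z'+\alpha zz'.
\]
A stratified module killed by $E$ is a representation of $G$.
The derivation $\partial=(1+\alpha z)\,d/dz$ is translation invariant, and $\partial z^{[l]}=z^{[l-1]}+l\alpha z^{[l]}$.

\begin{lem}
\label{lem:sen}
(1) On a stratified module killed by $E$,
\[
\varepsilon=\sum_{l\ge0}\Theta(\Theta-\alpha)\cdots(\Theta-(l-1)\alpha)\,z^{[l]}.
\]
In particular $\Theta=0$ if and only if $\varepsilon$ is the identity.

(2) Let $N\subset N'\subset N''$ be lattices with $N$ and $N''$ stable and $EN''\subset N$.
Then $N'$ is stable if and only if $\Theta$ preserves $N'/N\subset N''/N$.
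\end{lem}

\begin{proof}
(1) Write $\varepsilon(z)=\sum\varepsilon_lz^{[l]}$, so that $\varepsilon_0=1$ and $\varepsilon_1=\Theta$.
The coefficient of $z'$ in $\varepsilon(z*z')=\varepsilon(z)\varepsilon(z')$ gives $\partial\varepsilon=\varepsilon\Theta$.
This says that $\varepsilon_{l+1}=\varepsilon_l(\Theta-l\alpha)$.

(2) We have $p_0^*N''/p_0^*N'=\bigoplus_l(N''/N')z^{[l]}$.
So $N'$ is stable if and only if every $\varepsilon_l$ preserves $N'/N$. Now use (1).
\end{proof}

\begin{lem}
\label{lem:coh}
Let $m\ge1$. The complex $E^m\fS_A^{(\bullet)}/E^{m+1}\fS_A^{(\bullet)}$ has $H^2=0$.
Its module of $1$-cocycles is isomorphic to $\cO_K\otimes A$, functorially in $A$.
\end{lem}

\begin{proof}
This is the Hochschild complex of the rank one representation $V$ of $G$ given by the character $(1+\alpha z)^m$.
Since $1+\alpha z$ is a unit, the sequence
\[
0\to V\to V\otimes\cO(G)\xrightarrow{1\otimes\partial}V\otimes\cO(G)\to0
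\]
is exact. The representation $V\otimes\cO(G)$ is coinduced, hence acyclic. So $H^2(G,V)=0$.

A $1$-cocycle is an element $b\in\cO(G)$ with $b(z*z')=b(z)+(1+\alpha z)^mb(z')$.
It satisfies $b(0)=0$ and $\partial b=b_1(1+\alpha z)^m$, where $b_1$ is its coefficient of $z$.
So $b$ is determined by $b_1$. On the other hand,
\[
\int_0^z(1+\alpha t)^{m-1}\,dt=\frac{(1+\alpha z)^m-1}{m\alpha}
\]
lies in $\fS^{(1)}/E$ and has linear coefficient $1$.
It is a cocycle, as one sees after inverting $p$. So every value of $b_1$ occurs.
\end{proof}

\section{Counting equations}
\label{app:count}

A morphism of schemes has \emph{virtual dimension $\nu$} if, Zariski locally on source and target, it has the form
\[
\spec B[t_1,\dots,t_{r+\nu}]/(f_1,\dots,f_r)\longrightarrow\spec B .
\]
This property is preserved by base change and by passing to open subschemes, and virtual dimensions add under composition.
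A smooth morphism of relative dimension $\nu$ has virtual dimension $\nu$.
The zero locus of a section of a vector bundle of rank $r$ has virtual dimension $-r$.

Let $\cO'/\cO$ be finite unramified with residue field $\kappa$.
For a quotient $S'=(\cO'/p^a)[\![t_1,\dots,t_q]\!]/I'$ by a proper ideal, put
\[
\chi_a(S'):=q-\dim_\kappa(I'\otimes\kappa).
\]
Adding a variable $t$ together with a relation $t-f(t_1,\dots,t_q)$ raises both terms by one.
Any two presentations have a common enlargement by such steps, so $\chi_a(S')$ depends only on the $\cO'/p^a$-algebra $S'$.
Clearly $\chi_a(S'[\![X]\!])=\chi_a(S')+1$.
The complete local ring at a closed point of an $\cO/p^a$-scheme of virtual dimension $\nu$ has $\chi_a\ge\nu$.

\begin{lem}
\label{lem:count}
Let $S$ be a complete Noetherian local $\cO'$-algebra with residue field $\kappa$.
If $\chi_a(S/p^a)\ge\nu$ for all $a$, then $S\cong\cO'[\![t_1,\dots,t_{r+\nu}]\!]/(f_1,\dots,f_r)$ for some $r$.
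\end{lem}

\begin{proof}
Write $S=P/I$, where $P=\cO'[\![t_1,\dots,t_q]\!]$ has maximal ideal $\mathfrak m$.
The image of $I$ in $P/p^a$ is $I/(I\cap p^aP)$.
By the Artin--Rees lemma, $I\cap p^aP\subset\mathfrak mI$ for large $a$.
For such $a$ we get $\dim_\kappa I/\mathfrak mI=q-\chi_a(S/p^a)\le q-\nu$.
So $I$ is generated by $r=q-\nu$ elements.
\end{proof}

\end{document}
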